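# Vorticity direction and Navier–Stokes regularity up to the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a three-dimensional Navier–Stokes solution cannot become singular at a point if, at each time, the large vorticity near that point lies in a double cone of fixed aperture. The axis may depend on time arbitrarily, and the aperture need not be small. No Type I bound is assumed. The point may be interior, or lie on a curved wall with the no-slip or the Navier condition. In particular, the Constantin–Fefferman criterion holds under the no-slip condition, and it holds with any modulus of continuity in place of the Lipschitz or $\frac12$-Hölder modulus.

## 1. Introduction

Let $\Omega$ be $\mathbb R^3$, $\mathbb R^3_+$, or a smooth bounded domain, with boundary $\Gamma$ and outer normal $n$. We consider
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,$$
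with either the *no-slip condition* $u=0$ on $\Gamma$, or the *Navier condition*
$$u\cdot n=0,\qquad (2\,\mathbb Du\,n)_{\rm tan}+\alpha u=0\quad\text{on }\Gamma .$$
Here $\mathbb Du$ is the symmetric gradient and $\alpha\ge0$ is a constant. We write $\omega=\operatorname{curl}u$.

Chen, Liang and Tsai [8] point out a basic difference between the two conditions. The Navier condition supplies a boundary condition for $\omega$ and a local gradient estimate. At a no-slip wall the tangential vorticity has no local boundary condition, and $\nabla u$ can be unbounded where $u$ is bounded [17]. This has obstructed regularity theory based on vorticity. The main example is the criterion of Constantin and Fefferman, which assumes
$$|\sin\angle(\omega(x,t),\omega(y,t))|\le m(|x-y|)\quad\text{whenever }|\omega(x,t)|,\ |\omega(y,t)|>M. \tag{1.1}$$

### Previous results

*Without boundary.* Condition (1.1) implies regularity if $m(s)=Cs$ (Constantin–Fefferman [10]) or $m(s)=Cs^{1/2}$ (Beirão da Veiga–Berselli [4], localized by Grujić [15]). Smaller Hölder exponents are discussed as an open problem in [3]. Giga and Miura [13] allow any modulus of continuity of $\omega/|\omega|$, but assume the Type I bound $|u|\le C(T-t)^{-1/2}$.

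Lei, Ren and Tian [18] proved interior regularity of suitable weak solutions whose large vorticity lies in a double cone with a *fixed* axis. They also treat a bound on angles within each time slice, but must impose it on all of $\{\omega\ne0\}$. They note that they cannot remove this restriction, so that their result does not contain [4, 10].

*With boundary.* Criteria of Hölder type are known under slip conditions [5, 19]. Under the no-slip condition, Giga–Hsu–Maekawa [12] and Barker–Prange [2] prove alignment criteria for a flat wall, assuming the Type I bound. In [2] alignment is needed only on shrinking sets. Whether (1.1) with $m(s)=Cs$ alone implies regularity in $\mathbb R^3_+$ is the open problem (Q) of [2].

### New results

Let $x_0\in\overline\Omega$. We call $(u,p)$ a *local solution at $(x_0,T)$* if, in some cylinder $(\overline\Omega\cap B_{R_0}(x_0))\times(T-R_0^2,T)$, it is smooth, satisfies the equations and one of the two boundary conditions, and
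$$u\in L^\infty_tL^2_x,\qquad \nabla u\in L^2_{t,x},\qquad p\in L^{5/3}_{t,x}. \tag{1.2}$$
The point $(x_0,T)$ is *regular* if $u$ is bounded in a smaller cylinder of this form, and *singular* otherwise. The hypotheses of Theorems 1 and 2 are imposed only in the given cylinder.

**Theorem 1.** *Let $(u,p)$ be a local solution at $(x_0,T)$, with either boundary condition. Let $0<\delta\le1\le M$. Suppose that for each $t$ there is a unit vector $e(t)$ such that*
$$|\omega\cdot e(t)|\ge\delta|\omega|\qquad\text{wherever }|\omega(\cdot,t)|>M .$$
*Then $(x_0,T)$ is regular.*

No regularity of $t\mapsto e(t)$ is required. In the interior and at a no-slip wall, the axis may also vary in space, with no uniform modulus of continuity.

**Theorem 2.** *Let $(u,p)$ be a local solution at $(x_0,T)$, where $x_0\in\Omega$ or the boundary condition is no-slip. Let $0<\delta\le1\le M$. Suppose that for each $t$ there is $h_t\in C^1(\mathbb R^3)$ with $|\nabla h_t|\le1$ and*
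$$|\omega\cdot\nabla h_t|\ge\delta|\omega|\qquad\text{wherever }|\omega(\cdot,t)|>M. \tag{1.3}$$
*Then $(x_0,T)$ is regular.*

**Corollary 3.** *Let $u$ be a finite-energy strong solution in $\Omega\times[0,T)$, $T<\infty$, with either boundary condition. Suppose that (1.1) holds with $\limsup_{s\to0}m(s)<1$. Then $u$ extends as a strong solution beyond $T$.*

This answers (Q). It removes the Type I hypothesis from the criteria of [12, 13] for finite-energy solutions, and it covers every Hölder exponent. The last statement is new even in $\mathbb R^3$. Note that (1.1) is vacuous when $m=1$.

**Corollary 4 (almost closed vortex loops).** *Let $(x_0,T)$ be a singular point of a local solution, in the interior or on a no-slip wall. For all $\delta,M>0$ and all small $r>0$ there are a time $t\in(T-r^2,T)$ and arcs $c_1,\dots,c_j$ of integral curves of $\omega(\cdot,t)$, lying in $B_r(x_0)\cap\{|\omega|>M\}$, such that, with $c_{j+1}=c_1$,*
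$$\sum_i|\operatorname{start}(c_{i+1})-\operatorname{end}(c_i)|<\delta\sum_i\operatorname{length}(c_i).$$

### Method

From [18] we take the idea of reversing the vorticity in one half of the cone, and of deriving Type I bounds from a bound on its flux. In [18] the flux is controlled through an evolution equation, which uses a fixed axis and the absence of a wall. We argue at one time instead, in three steps.

1. Quantitative partial regularity bounds $\int_{\{|\omega|\le2M\}}|\nabla\omega|$ outside a thin wall layer, uniformly in time. So little flux leaks between the two halves of the cone.
2. The wall layer can be cut off. Under the no-slip condition this uses only $\omega\cdot n=0$. Under the Navier condition, the flux through the wall has a sign up to lower-order terms.
3. A Morawetz-type inequality shows that, at most scales, the vorticity is small on some ball. Unique continuation spreads the smallness, and the flux inequality carries it to all smaller scales.

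## 2. Scaled quantities

We prove Theorems 1 and 2 together, taking $h_t(x)=e(t)\cdot x$ in Theorem 1. The *Navier case* means that $x_0\in\Gamma$ and the Navier condition holds. In that case $h_t$ is always linear.

Translate and rescale so that $(x_0,T)=(0,0)$, $h_t(0)=0$, and the hypotheses hold in $(\overline\Omega\cap B_4)\times(-4,0)$. Let $d=\operatorname{dist}(\cdot,\Gamma)$. We may assume that either $B_4\subset\Omega$, or $0\in\Gamma$ and $\Gamma$ is a nearly flat graph in a large ball. In the second case, the inner normal $\nu=\nabla d$ and the nearest-point projection $\Pi$ onto $\Gamma$ are smooth in $\overline\Omega\cap B_3$, and we may assume $|\nu-\nu(0)|\le\delta/2$ there. In the first case, statements about the wall should be ignored.

Constants may depend on $\Omega,\alpha,\delta,M$ and the norms in (1.2), but never on $t$ or $h_t$. Volume integrals are restricted to $\Omega$.

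For $z=(x,t)$ with $x\in\overline\Omega\cap B_2$, $-2<t<0$, and $r\le1$, put
$$Q_r(z)=(\Omega\cap B_r(x))\times(t-r^2,t).$$
The solution is smooth on the closure of this cylinder. After rescaling, the sets $\Omega\cap B_r(x)$ are uniformly Lipschitz. We write $\|\cdot\|_{q,s}$ for the $L^s_tL^q_x$ norm. Hölder norms are parabolic.

We use the following known results, with $1<q,s<\infty$.

**(S1) Local Stokes estimate.** If $(v,\pi)$ is a weak solution pair of the Stokes system with force $f$ in $Q_1$, with either boundary condition on $\Gamma$, then
$$\|(\partial_tv,\nabla^2v,\nabla\pi)\|_{q,s;Q_{1/2}}\lesssim\|(f,v,\nabla v,\pi)\|_{q,s;Q_1}.$$
See [9, Theorems 1.1 and 1.3], and [21], [8, Theorem 1.2] for flat walls. The constant depends on the wall and on $\alpha$ only through upper bounds for the $C^3$ norm of the graph and for $\alpha$. It is therefore uniform when we zoom in. Other pairs of radii, and centres off the wall, follow by covering and the interior estimate.

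**(S2) Maximal regularity.** On time intervals of bounded length, the Stokes problem in $\Omega$ with zero initial data has a solution with $\|(\partial_tv,\nabla^2v,\nabla\pi)\|_{q,s}\lesssim\|f\|_{q,s}$. See [14, 20, 23]. This estimate is scale invariant.

**(S3) Interior estimate.** If a smooth Navier–Stokes solution satisfies $|u|\le C_0$ in an interior cylinder $Q_1$, then $|\nabla^ku|\le C(k,C_0)$ in $Q_{1/2}$. See [22] and [7, Lemma A.2].

With norms over $Q_r(z)$, and $\bar p(t)$ the spatial mean, define the scale-invariant quantities
$$D=r^{-1/2}\|\nabla u\|_{2,2},\qquad Y=r^{-1/2}\|u\|_{2,\infty}+D,\qquad V=r^{-3/2}\|u\|_{2,2},$$
$$N=r^{-3/4}\|u\|_{\frac{12}5,4},\qquad P=r^{-5/4}\|p-\bar p\|_{\frac{12}7,\frac43},\qquad X=Y+P .$$
We write $X(z,r)$ or $X(r)$, and similarly for the others. Interpolation gives $V\lesssim N\lesssim Y$.

The next two lemmas give the $\varepsilon$-regularity theory we need, for both boundary conditions. They follow the scheme of [6] and Seregin's splitting of the pressure (see [21]).

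**Lemma 2.1.** *For $0<\theta\le\frac12$,*
$$Y(r/2)^2\lesssim V(r)^2+N(r)^2D(r)+N(r)P(r), \tag{2.1}$$
$$V(\theta r)+P(\theta r)\le C\theta X(r)+C_\theta N(r)D(r). \tag{2.2}$$
*There is a fixed $\vartheta\in(0,1)$ such that*
$$X(\vartheta r)\le\tfrac12X(r)+CN(r)\big(D(r)^{1/2}+D(r)\big). \tag{2.3}$$
*For $r\le\frac14$ and $J=r^{-5/3}\iint_{Q_{4r}}(|u|^{10/3}+|p|^{5/3})$,*
$$X(r)\lesssim J^{3/10}+J^{9/10}. \tag{2.4}$$

*Proof.* Rescale to $r=1$. Hölder's inequality gives $\||u||\nabla u|\|_{\frac{12}{11},\frac43}\le ND$.

Test the equation with $u\varphi^2$, where $\varphi$ is a cutoff. The wall term $\int_\Gamma\varphi^2u\cdot\partial_nu$ vanishes under the no-slip condition. Under the Navier condition,
$$u\cdot\partial_nu=-\alpha|u|^2+u\cdot(u\cdot\nabla)n=O(|u|^2),$$
and the trace inequality absorbs this term at the cost of $CV^2$. Thus
$$Y(\tfrac12)^2\lesssim V^2+\int\Big|\int(\tfrac12|u|^2+p)\,u\cdot\nabla\varphi^2\,dx\Big|\,dt. \tag{2.5}$$
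Since $\int u\cdot\nabla\varphi^2\,dx=0$, we may subtract spatial means from $|u|^2$ and $p$. The Sobolev–Poincaré inequality for $W^{1,12/11}\subset L^{12/7}$ gives (2.1).

Let $(v_1,\pi_1)$ be given by (S2), starting at the bottom of $Q_1$, with $f=-(u\cdot\nabla u)1_{Q_1}$. In $Q_1$, the field $v_1$ is bounded by $CND$ in $L^\infty_tL^{12/11}_x$ and in $L^{4/3}_tW^{2,12/11}_x\subset L^{4/3}_tL^4_x$. Hence
$$\|v_1\|_{2,2}+\|\pi_1-\bar\pi_1\|_{\frac{12}7,\frac43}\lesssim ND .$$
The pair $(v_2,\pi_2)=(u-v_1,p-\pi_1)$ solves the unforced Stokes system in $Q_1$. Subtract the mean of $\pi_2$ and apply (S1) with $s=\frac43$ and successively $q=\frac{12}{11},\frac{12}7,4,12$. Since $W^{2,1}_{12,4/3}\subset C^{1/5}$, we get
$$\|v_2\|_{C^{1/5}(Q_{1/2})}+\|\nabla\pi_2\|_{12,\frac43;Q_{1/2}}\lesssim X+ND.$$
So $(v_2,\pi_2)$ contributes at most $C\theta(X+ND)$ to $V(\theta)$, and $C\theta^{5/4}(X+ND)$ to $P(\theta)$. This proves (2.2).

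Insert (2.2), $N(\theta)\le\theta^{-3/4}N$ and $D(\theta)\le\theta^{-1/2}D$ into (2.1) at radius $\theta$. This yields
$$X(\theta/2)\le C\theta^{1/8}X+C_\theta N(D^{1/2}+D),$$
and hence (2.3).

Finally, (2.5) on $Q_4$ gives $Y(2)^2\lesssim J^{3/5}+J^{9/10}$. Estimate (S1) with $(q,s)=(\frac{12}{11},\frac43)$ gives $P(1)\lesssim Y(2)^2+Y(2)+J^{3/5}$. These imply (2.4). ∎

**Lemma 2.2.** *There is $\varepsilon_0>0$ such that $X(z,r)\le\varepsilon_0$ implies:*

1. *$X(z',r')\lesssim X(z,r)$ for $z'\in\overline{Q_{r/2}(z)}$ and $r'\le r/2$;*
2. *after rescaling to $r=1$, $|u|\le8$ in $Q_{1/4}$ and $\|u\|_{C^{1/5}(Q_{1/8})}\lesssim1$.*

*Proof.* We have $X(z',r/2)\lesssim X(z,r)$. For small $X$, (2.3) gives $X(\vartheta r')\le\frac34X(r')$. This proves part 1.

If $|u|\le2$ in a rescaled cylinder $Q_1$, then $|u\cdot\nabla u|\le2|\nabla u|$. The iteration of (S1) used above then gives
$$\|u\|_{C^{1/5}(Q_{1/2})}\lesssim X(1). \tag{2.6}$$
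Let $r=1$ and $\|(x,t)\|=\max(|x|,|t|^{1/2})$. Suppose that $(\frac12-\|z'-z\|)|u(z')|$ has a maximum larger than $2$ on $\overline{Q_{1/2}(z)}$, attained at $z_*$. Put $\lambda=1/|u(z_*)|$. Then $|u|\le2/\lambda$ in $Q_\lambda(z_*)$. By (2.6) and part 1,
$$1\lesssim X(z_*,\lambda)\lesssim\varepsilon_0,$$
which is false for small $\varepsilon_0$. So $|u|\le8$ in $Q_{1/4}$, and (2.6) at radius $\frac14$ gives the Hölder bound. ∎

## 3. The regularity scale

For $x\in\overline\Omega\cap\overline B_1$ and $-1<t<0$, define
$$\rho_t(x)=\sup\big\{r\le\tfrac14:\ X((x',t),r')\le\varepsilon_0\text{ whenever }x'\in\overline\Omega,\ |x'-x|+r'\le r\big\}.$$
This function is $1$-Lipschitz in $x$. By Lemma 2.2 there is $\varepsilon_1>0$ such that, for $r\le\frac14$,
$$X((x,t),r)\le\varepsilon_1\quad\Longrightarrow\quad\rho_t(x)\ge r/2. \tag{3.1}$$
Since the solution is smooth for $t<0$, we have $\rho_t>0$. Put
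$$S=\{x:\ \liminf_{t\uparrow0}\rho_t(x)=0\}.$$
This set is compact. By Lemma 2.2, **it suffices to prove $0\notin S$.**

The Vitali covering argument of [6] gives, for any space-time function $g\in L^2$,
$$\lim_{r\to0}\frac1r\int_{-r^2}^0\int_{B_r(x)}|g|^2=0\qquad\text{for }\mathcal H^1\text{-almost every }x. \tag{3.2}$$

**Lemma 3.1.** *The set $\{\rho_t\le\lambda\}$, $0<\lambda\le1$, is covered by $C\lambda^{-5/3}$ balls of radius $\lambda$, uniformly in $t$. Moreover, $\mathcal H^1(S)=0$.*

*Proof.* We may assume $\lambda$ is small. If $\rho_t(x)\le\lambda$, then $X((x,t),4\lambda)>\varepsilon_1$. By (2.4),
$$\iint_{Q_{16\lambda}(x,t)}(|u|^{10/3}+|p|^{5/3})\gtrsim\lambda^{5/3}.$$
The integrand is integrable by (1.2). Summing over a maximal $\lambda$-separated set proves the first claim.

Let $x$ satisfy (3.2) with $g=\nabla u$, and fix a sufficiently small $r$. For each $j$ and all $t$ close enough to $0$, the quantities $D((x,t),\vartheta^ir)$, $i<j$, are small. Then (2.3) gives
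$$X((x,t),\vartheta^jr)\le(\tfrac34)^jX((x,t),r).$$
The last factor is bounded in $t$ by (2.4). Taking $j$ large and using (3.1), we get $x\notin S$. ∎

Fix $\gamma=\frac1{10}$. The next lemma shows that the components of $\omega$ which have a boundary condition are controlled at the wall, even though the others need not be.

**Lemma 3.2.** *Write $\rho=\rho_t(x)$ and $d=d(x)$. Then $|u|\lesssim\rho^{-1}$ in $Q_{\rho/8}(x,t)$, and at $(x,t)$,*
$$|\nabla^ku|\lesssim_k\min(\rho,d)^{-k-1},\qquad|\omega|\lesssim\rho^{-2}+\rho^{-1-\gamma}d^{\gamma-1}. \tag{3.3}$$
*If $d\le\rho/100$, then also*
$$|\omega\cdot\nu|\lesssim\rho^{-2-\gamma}d^\gamma\qquad\text{(no-slip)}, \tag{3.4}$$
$$|\omega\times\nu|\lesssim|u(\Pi x,t)|+\rho^{-2-\gamma}d^\gamma\qquad\text{(Navier)}. \tag{3.5}$$

*Proof.* The bounds on $u$ and $\nabla^ku$ follow from Lemma 2.2 and (S3). For the rest we may assume $d\le\rho/100$. Rescale $\rho/2$ to $1$, so that $\|u\|_{C^{1/5}(Q_{1/8})}\lesssim1$.

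Around any point of $Q_{1/16}$, rescale an interior cylinder of radius $d/10$ to unit size. The new velocity has oscillation $O(d^{6/5})$, and all its spatial derivatives are bounded by (S3). By interpolation, its first two derivatives are $O(d^{11/10})$. Hence in $Q_{1/16}$,
$$|\nabla u|\lesssim d^{\gamma-1},\qquad|\nabla^2u|\lesssim d^{\gamma-2}.$$
This completes (3.3). The vorticity equation now gives $|(\partial_t-\Delta)\omega|\lesssim d^{\gamma-2}$.

Under the no-slip condition, set $w=\omega\cdot\nu$.

Under the Navier condition, $(\omega\times n)\cdot\tau=-\alpha u\cdot\tau+2u\cdot\partial_\tau n$ for tangent vectors $\tau$. So $\omega\times\nu=Lu$ on $\Gamma$, with a smooth matrix $L$. Extend $Lu$ to a Hölder function of $(x,t)$ and mollify it at the parabolic scale $d(x)$. The resulting function $U$ satisfies
$$|U-(Lu)\circ\Pi|\lesssim d^\gamma,\qquad|\nabla U|\lesssim d^{\gamma-1},\qquad|\partial_tU|+|\nabla^2U|\lesssim d^{\gamma-2}.$$
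Set $w=\omega\times\nu-U$.

In both cases $w$ is continuous and vanishes on $\Gamma$. Let $\varphi$ be a cutoff for $Q_{1/16}$ that equals $1$ at the centre $(x,t)$. Then $\varphi w$ vanishes on the parabolic boundary, and $|(\partial_t-\Delta)(\varphi w)|\lesssim d^{\gamma-2}$. Since the wall is nearly flat,
$$-\Delta d^\gamma=\gamma(1-\gamma)d^{\gamma-2}-\gamma d^{\gamma-1}\Delta d\gtrsim d^{\gamma-2}.$$
The maximum principle, applied to each component, gives $|\varphi w|\lesssim d^\gamma$. Scaling back proves (3.4) and (3.5). ∎

## 4. A flux inequality at a fixed time

Fix $t$ and omit it from the notation. Put $A=50$ and $k=12A$.

**Lemma 4.1.** *Let $f\in C^k(I)$, where $I$ is an interval, and suppose $|I|^k|f^{(k)}|\le\Lambda$ with $\Lambda\ge1$. Then*
$$\int_I|f'|\,1_{\{|f|\le2M\}}\lesssim\Lambda^{1/k}.$$

*Proof.* Split $I$ into $\lceil\Lambda^{1/k}\rceil$ equal intervals. On each, a Taylor polynomial $g$ of degree $k-1$ satisfies $|f-g|\le1$ and $\int|f'-g'|\le1$. Since $g$ has at most $k$ monotone pieces, $\int|g'|1_{\{|g|\le2M+1\}}\le k(4M+2)$. ∎

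The next estimate does not use the geometric hypothesis.

**Lemma 4.2.** *With $a=3/(k+1)$, for all $r\le\frac14$,*
$$\int_{B_r\cap\{d\ge\rho^A\}}|\nabla\omega|\,1_{\{|\omega|\le2M\}}\lesssim r^a .$$

*Proof.* Let $\ell=\min(\rho,d,r)$, which is $1$-Lipschitz. Cover $B_r\cap\{d\ge\rho^A\}$, with bounded overlap, by cubes centred at points $x$ of this set and of side $\ell(x)/10$. The cubes lie in $\Omega\cap B_{2r}$. On each, $\rho$ and $d$ are comparable to their central values, and $|\nabla^k\omega|\lesssim\ell^{-k-2}$ by (3.3).

Apply Lemma 4.1 with $\Lambda=C\ell^{-2}$ to each component of $\omega$, along each coordinate direction. A cube contributes at most
$$C\ell^{2-2/k}\approx\int_{\rm cube}\ell^{-1-2/k}.$$
On the cubes we have $d^{-3/k}\lesssim\rho^{-3A/k}=\rho^{-1/4}$. Therefore
$$\ell^{-1-2/k}\lesssim r^{-1-2/k}+g,\qquad g=\rho^{-5/4}+d^{-1+1/k}\rho^{-1/4}.$$
By Lemma 3.1,
$$|\{\rho\le\lambda\}|\lesssim\lambda^{4/3},\qquad|\{\rho\le\lambda,\ d\le s\}|\lesssim\lambda^{1/3}s .$$
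Summing over dyadic $\lambda$ and $s$ shows that $g$ is bounded in $L^{1+1/k}(B_1)$, uniformly in $t$. Hölder's inequality gives $\int_{B_{2r}}g\lesssim r^a$. The remaining term contributes $O(r^{2-2/k})$. ∎

We now use (1.3). In the Navier case, choose the sign of $e$ so that $e\cdot\nu(0)\ge0$. Then $e\cdot\nu\ge-\delta/2$ throughout.

Let $\beta(s)=\min(1,(s-1)_+)$. On $\Omega\cap B_{1/4}$ define
$$\sigma=\operatorname{sgn}(\omega\cdot\nabla h)\,\beta(|\omega|/M),\qquad\chi=\beta(d/\rho^A),\qquad b=\chi\sigma\omega .$$
By (1.3), the sign is locally constant on $\{|\omega|>M\}$. So $b$ is Lipschitz, and it vanishes near $\Gamma$. Let $\mathcal L=\{\rho^A\le d\le2\rho^A\}$.

**Proposition 4.3.** *We have*
$$b\cdot\nabla h\ge\delta|b|,\qquad|b|\le|\omega|\le|b|+C(1+d^{\gamma/2-1}). \tag{4.1}$$
*Moreover, $\operatorname{div}b\ge-G$, where $G=G_1+G_2$ and:*

- *$G_1\ge0$ and $\int_{B_r}G_1\lesssim r^a$ for $r\le\frac14$;*
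- *$G_2=C\rho^{-A}1_{\mathcal L}\,|u\circ\Pi|$ in the Navier case, and $G_2=0$ otherwise.*

*Proof.* Since $A\gamma/2\ge2+\gamma$,
$$\rho^{-2-\gamma}d^{\gamma-1}\lesssim d^{\gamma/2-1}\qquad\text{on }\{d\le2\rho^A\}. \tag{4.2}$$
By (3.3), $|\omega|/\rho\lesssim d^{\gamma/2-1}$ on this set. Outside it, $|\omega|\le|b|+2M$. With (1.3), this gives (4.1).

Because $\operatorname{div}\omega=0$, almost everywhere
$$\operatorname{div}b=\chi\,\omega\cdot\nabla\sigma-1_{\mathcal L}\,A\,d\rho^{-A-1}\sigma\omega\cdot\nabla\rho+1_{\mathcal L}\,\rho^{-A}\sigma\omega\cdot\nu .$$
The first term is bounded in modulus by $2\chi|\nabla\omega|1_{\{|\omega|\le2M\}}$, and Lemma 4.2 applies. The second is $O(|\omega|/\rho)=O(d^{\gamma/2-1})$. Under the no-slip condition, the third is also $O(d^{\gamma/2-1})$, by (3.4) and (4.2). Note that $\int_{B_r}d^{\gamma/2-1}\lesssim r^2$.

In the Navier case, put $b_0=\sigma\omega$. Wherever $b_0\cdot\nu<0$,
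$$\delta|b_0|\le b_0\cdot e\le(b_0\cdot\nu)(\nu\cdot e)+|b_0\times\nu|\le\tfrac\delta2|b_0|+|\omega\times\nu| .$$
Thus $b_0\cdot\nu\ge-\frac2\delta|\omega\times\nu|$ everywhere. By (3.5) and (4.2), the third term is at least $-G_2-Cd^{\gamma/2-1}$. ∎

On $\mathcal L$ we have $\rho\approx\rho\circ\Pi$. Integrating along normals gives, for $E\subset\Gamma$,
$$\int_{\Pi^{-1}(E)}G_2\lesssim\int_E|u|\,dS. \tag{4.3}$$

For $\psi\in W^{1,1}(\Omega)$ with $\psi\ge0$ and support in $B_{1/4}$, integration by parts gives the **flux inequality**
$$\int b\cdot\nabla\psi\le\int\psi\,G. \tag{4.4}$$

Let $\Theta(s)=\min(1,\frac12(1+s)_+)$ and $\kappa=\delta/2$. Let $\varphi\in C_c^\infty(B_{1/4})$ with $0\le\varphi\le1$. Taking $\psi=\varphi\,\Theta((h-h(x_1))/s)$ gives, for every ball $B_s(x_1)$,
$$\frac1s\int_{B_s(x_1)}\varphi|b|\lesssim\int|b||\nabla\varphi|+\int\varphi G. \tag{4.5}$$
On $\{|h|<\kappa|x|\}$ we have $b\cdot\nabla(h/|x|)\ge(\delta-\kappa)|b|/|x|$. So taking $\psi=\varphi\,\Theta(h/(\kappa|x|))$ gives the Morawetz-type inequality
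$$\int_{\{|h|<\kappa|x|\}}\varphi\frac{|b|}{|x|}\lesssim\int|b||\nabla\varphi|+\int\varphi G. \tag{4.6}$$

## 5. Scale-invariant bounds

For a positive measure $\mu$, put
$$[\mu]=\sup_{x,r}\frac{\mu(B_r(x))}r,\qquad I\mu(x)=\int\frac{d\mu(y)}{|x-y|^2}.$$
We use the following case of Adams's inequality [1]:
$$\|I\mu\|_{L^{12/7}(B_r(x))}\lesssim r^{3/4}[\mu]. \tag{5.1}$$
To see it, take $r=1$. The mass outside $B_2(x)$ contributes $O([\mu])$ pointwise. For the remaining part $\mu_0$, Hedberg's splitting [16] gives $I\mu_0\lesssim([\mu]\,\mathcal M\mu_0)^{1/2}$, where $\mathcal M$ is the maximal function. The weak $(1,1)$ inequality then bounds $I\mu_0$ in weak $L^2$ by $C[\mu]$.

**Lemma 5.1.** *Let $R$ be sufficiently small. Let $w$ be smooth on $\overline\Omega$, supported in $B_{2R}$, with $w\cdot n=0$ on $\Gamma$. Put $\mu=|\operatorname{curl}w|\,dx$ on $\Omega$ and $\mu'=|w|\,dS$ on $\Gamma$. Then, with constants independent of $R$,*
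$$|w|\lesssim I(\mu+\mu')+\|\operatorname{div}w\|_\infty,\qquad[\mu']\lesssim[\mu]+\|\operatorname{div}w\|_\infty .$$

*Proof.* Let $Z=\operatorname{curl}w$ and $\Phi(x)=1/(4\pi|x|)$. The Helmholtz formula for the zero extension of $w$ reads
$$w1_\Omega=\operatorname{curl}\Phi*(Z1_\Omega-n\times w\,dS)-\nabla\Phi*(1_\Omega\operatorname{div}w). \tag{5.2}$$
This gives the first bound.

Let $x\in\Gamma$ with $w(x)\ne0$, and put $\tau=w(x)/|w(x)|$. Take the $\tau$-component of (5.2) and approach $x$ along the normal from outside $\Omega$. In the surface term,
$$\tau\cdot\big(\nabla\Phi\times(n\times w)\big)=(\tau\cdot n)(\nabla\Phi\cdot w)-(\tau\cdot w)(\nabla\Phi\cdot n).$$
Here $\tau\cdot n(y)=O(|x-y|)$. The last term is a double layer. Its limit is $\pm\frac12|w(x)|$ plus an integral with kernel $O(|x-y|^{-1})$. Hence, with $F(y)=\tau\times\nabla\Phi(x-y)$,
$$|w(x)|\lesssim\Big|\int_\Omega Z\cdot F\Big|+\int\frac{d\mu'(y)}{|x-y|}+\|\operatorname{div}w\|_\infty .$$

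We have $|\tau\cdot\nu(y)|\lesssim|x-y|$ and $|(x-y)\cdot\nu(y)|\lesssim d(y)+|x-y|^2$. So the part of $F$ orthogonal to $\nu$ satisfies
$$|F\times\nu|\lesssim\frac{d(y)}{|x-y|^3}+\frac1{|x-y|}.$$
For the normal part, we use $\operatorname{div}Z=0$ and $d|_\Gamma=0$:
$$\int_\Omega(F\cdot\nu)\,Z\cdot\nabla d=-\int_\Omega d\;Z\cdot\nabla(F\cdot\nu).$$
A sphere of radius $\epsilon$ around $x$ contributes only $O(\epsilon)$ to this integration by parts. Altogether,
$$|w(x)|\lesssim\int\frac{d(y)}{|x-y|^3}\,d\mu(y)+\int\frac{d(\mu+\mu')(y)}{|x-y|}+\|\operatorname{div}w\|_\infty .$$

Integrate over $x\in\Gamma\cap B_{2R}\cap B_r(x_1)$, where $r\le2R$. The two kernels integrate to at most $Cj(y)$ and $CRj(y)$ respectively, where $j(y)=\min(1,r^2|y-x_1|^{-2})$. A dyadic decomposition gives $\int j\,d\mu\lesssim r[\mu]$, and likewise for $\mu'$. Therefore
$$[\mu']\lesssim[\mu]+R[\mu']+\|\operatorname{div}w\|_\infty .$$
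Since $[\mu']<\infty$, the middle term is absorbed when $R$ is small. ∎

**Proposition 5.2.** *There are $R,r_0,K>0$ and $t_0<0$ such that, for all $t\in[t_0,0)$:*

- **(a)** *$\int_{B_r(x)\cap B_R}|\omega|\le Kr$ for all $x$ and $r$;*
- **(b)** *$\int_{B_r}G\le Kr^a$ for $r\le R/2$;*
- **(c)** *$\int_{B_R\cap\{|h|<\kappa|x|\}}|\omega|/|x|\le K$;*
- **(d)** *$X((x,t),r)\le K$ for $x\in\overline\Omega\cap B_{R/2}$ and $r\le r_0$.*

*Proof.* Since $\mathcal H^1(S)=0$, there are arbitrarily small $R$ with $S\cap\partial B_R=\emptyset$. The functions $\rho_t$ are uniformly Lipschitz. By compactness, there are $c\in(0,R)$ and $t_0<0$ such that
$$\rho_t\ge c\quad\text{on the shell }\overline\Omega\cap\{R\le|x|\le R+c\},\qquad 2t_0\le t<0 .$$
Take $\varphi\in C_c^\infty(B_{R+c})$ with $0\le\varphi\le1$ and $\varphi=1$ on $B_R$. Below, $C_R$ may depend on these choices, while $C$ does not.

By Lemma 3.2, $|u||\nabla\varphi|\le C_R$ and $\int|b||\nabla\varphi|\le C_R$. Suppose $x\in\mathcal L\cap\operatorname{supp}\varphi$ and $\Pi x\notin B_R$. Then the segment $[x,\Pi x]$ meets the shell. So $\rho\gtrsim c$ on this segment, and $G_2(x)\le C_R$. With (4.3), we obtain
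$$\int|b||\nabla\varphi|+\int\varphi G\le C_R+C\int_{\Gamma\cap B_R}|u|\,dS. \tag{5.3}$$

Let $K(t)=[\varphi|\omega|\,dx]$, which is finite. Apply Lemma 5.1 to $w=\varphi u$. It gives $[\mu']\le CK(t)+C_R$, so the last integral in (5.3) is at most $CRK(t)+C_R$. By (4.1) and (4.5),
$$K(t)\le C_R+CRK(t).$$
Fix $R$ with $CR\le\frac12$. Then $K(t)$, $[\mu]$, $[\mu']$ and the left side of (5.3) are bounded uniformly for $t\ge2t_0$. This proves (a). Part (b) follows from (4.3) and $\Pi(B_r)\subset B_{2r}$. Part (c) follows from (4.6) and (4.1), since $(1+d^{\gamma/2-1})/|x|$ is integrable.

For (d), take $r_0=\min(R/2,|t_0|^{1/2})$. Lemma 5.1 and (5.1) give $\|u\|_{L^{12/7}(B_r(x))}\lesssim r^{3/4}$ at every time in the cylinders concerned. The interpolation inequality $\|u\|_{12/5}\le\|u\|_{12/7}^{3/5}\|u\|_6^{2/5}$ then yields $N\lesssim Y^{2/5}$. By (2.1) and (2.2), with the right sides evaluated at radius $r$,
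$$Y(\theta r/2)^2\le C_\theta\big(Y^{4/5}+Y^{9/5}+Y^{2/5}P\big),\qquad P(\theta r/2)\le C\theta(Y+P)+C_\theta Y^{7/5}.$$
So $W=1+Y^{3/2}+P$ satisfies
$$W(\theta r/2)\le C\theta W(r)+C_\theta W(r)^{19/20}.$$
For a fixed small $\theta$, Young's inequality gives $W(\theta r/2)\le\frac12W(r)+C$. Since $W(r_0)$ is uniformly bounded by (2.4), iteration proves (d). ∎

## 6. Compactness and propagation of smallness

Let $t_i\in[t_0,0)$ and $r_i\to0$. Define
$$u_i(x,s)=r_iu(r_ix,t_i+r_i^2s),\qquad s\le0,$$
on $\Omega_i=\Omega/r_i$, and extend it by zero. Let $\omega_i=\operatorname{curl}u_i$ in $\Omega_i$. The domains $\Omega_i$ converge to a domain $H$, which is $\mathbb R^3$ or a half-space. Let $\rho_i(x)=\min(1,r_i^{-1}\rho_{t_i}(r_ix))$, extended to a $1$-Lipschitz function on $\mathbb R^3$.

**Lemma 6.1.** *Along a subsequence, $u_i\to v$ in $L^4_tL^{12/5}_x$ on bounded sets, and $\rho_i\to\rho_\infty$ locally uniformly. The limit satisfies $Y(v;(x,0),r)\le K$ for all $x\in\overline H$ and $r>0$. The closed set*
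$$\Sigma=\{x\in\overline H:\rho_\infty(x)=0\}$$
*has $\mathcal H^1(\Sigma)=0$, and it is empty if $v=0$.*

*Proof.* By Proposition 5.2(d), the energies and pressures are locally bounded. The equation and the Aubin–Lions lemma give strong $L^2$ convergence away from $\partial H$. The energy also bounds $u_i$ in $L^6_tL^{18/7}_x$ on bounded sets. Interpolation gives the stated convergence, up to the wall. The bound on $Y$ follows by lower semicontinuity, and the convergence of $\rho_i$ by Arzelà–Ascoli.

If $X\le K$ at all scales up to $r$, iterating (2.3) gives
$$X(\vartheta^jr)\le2^{-j}K+C_{j,K}N(r).$$
Fix $j$ with $2^{-j}K\le\varepsilon_1/2$. By (3.1), there is $\varepsilon_2>0$ such that $N(r)\le\varepsilon_2$ forces the regularity scale to be at least $\vartheta^jr/2$. Apply this to $u_i$ at points $x_i\in\overline\Omega_i$ with $x_i\to x$. Strong convergence shows that
$$N(v;(x,0),r)<\varepsilon_2\ \text{ for some }r\quad\Longrightarrow\quad x\notin\Sigma. \tag{6.1}$$
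In particular, $\Sigma$ is empty if $v=0$.

Split $v$ into its spatial mean $\bar v$ and the remainder, and use $\|v-\bar v\|_{12/5}\lesssim\|v\|_2^{3/4}\|\nabla v\|_2^{1/4}$. This gives
$$N(v;\theta r)\le C\theta K+C_\theta K^{3/4}D(v;r)^{1/4}.$$
By (3.2), the hypothesis of (6.1) therefore holds for $\mathcal H^1$-almost every $x$. ∎

We use the unique continuation theorem of Escauriaza, Seregin and Šverák [11, Theorem 4.1], with time reversed:

> Let $\zeta\in W^{2,1}_2(B_r\times(-\tau,0))$ be vector valued. Suppose that $|\partial_s\zeta-\Delta\zeta|\le C(|\zeta|+|\nabla\zeta|)$, and that $|\zeta|\le C_j(|x|+|s|^{1/2})^j$ for every $j$. Then $\zeta(\cdot,0)=0$ in $B_r$.

**Lemma 6.2.** *For every $\eta>0$ there are $c_\eta,r_\eta>0$ with the following property. If $t\in[t_0,0)$, $r\le r_\eta$ and $y\in\overline\Omega\cap\partial B_r$, then*
$$\int_{B_{\kappa r/4}(y)}|\omega(\cdot,t)|\le c_\eta r\quad\Longrightarrow\quad\int_{B_r}|\omega(\cdot,t)|\le\eta r .$$

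*Proof.* Otherwise we obtain a sequence as in Lemma 6.1, and points $y_i\to y_\infty\in\overline H$, such that
$$\int_{B_{\kappa/4}(y_i)}|\omega_i(\cdot,0)|\to0,\qquad\int_{B_1}|\omega_i(\cdot,0)|>\eta. \tag{6.2}$$

Let $x\in H\setminus\Sigma$. By Lemma 3.2 and (S3), the $u_i$ and all their spatial derivatives are bounded in a fixed backward cylinder at $(x,0)$. The vorticity equation then bounds $\partial_s\nabla^j\omega_i$. So $\omega_i\to\zeta=\operatorname{curl}v$ uniformly there, with all spatial derivatives and up to $s=0$. The limit satisfies
$$\partial_s\zeta-\Delta\zeta=\zeta\cdot\nabla v-v\cdot\nabla\zeta,$$
and all spatial derivatives of $v$ are bounded in this cylinder.

Let $O$ be the interior of the zero set of $\zeta(\cdot,0)$ in $H\setminus\Sigma$. It is nonempty by (6.2). The equation gives $|\partial_s\nabla^j\zeta|\lesssim_j\sum_{l\le j+2}|\nabla^l\zeta|$. By induction on $m$, near any point of $O$ we have $|\nabla^j\zeta|\le C_{j,m}|s|^m$ for all $j$ and $m$. The unique continuation theorem now shows that $O$ is relatively closed in $H\setminus\Sigma$. This set is connected, because $\Sigma$ is closed and $\mathcal H^1$-null. Hence $\omega_i(\cdot,0)\to0$ on $H\setminus\Sigma$.

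It remains to exclude concentration on $\Sigma$ or on the wall. Given $\epsilon>0$, cover $\Sigma\cap\overline B_1$ by finitely many open balls whose radii sum to less than $\epsilon$. By Proposition 5.2(a), these balls contribute at most $K\epsilon$ to $\int_{B_1}|\omega_i(\cdot,0)|$. On the rest of $\Omega_i\cap B_1$, the functions $\rho_i$ are bounded below for large $i$. There (3.3) gives
$$|\omega_i(\cdot,0)|\le C_\epsilon\big(1+\operatorname{dist}(\cdot,\partial\Omega_i)^{\gamma-1}\big),$$
which is uniformly integrable. Thus $\limsup_i\int_{B_1}|\omega_i(\cdot,0)|\le K\epsilon$. For small $\epsilon$ this contradicts (6.2). ∎

## 7. Proof of Theorems 1 and 2

**Step 1: the scaled vorticity tends to zero.** We claim that
$$\lim_{s\to0}\ \sup_{t_0\le t<0}\ \frac1s\int_{B_s}|\omega(\cdot,t)|=0. \tag{7.1}$$

Fix $\eta>0$. Choose a small $r_*\le\min(r_\eta,R/2)$ with $r_*^a\le\eta$, and an integer $m>2K/c_\eta$. These choices do not depend on $t$. Fix $t$ and consider the radii $r_j=2^{-j}r_*$, $1\le j\le m$. There are two cases.

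*Case 1: for each $j$ there is $y_j\in\overline\Omega\cap\partial B_{r_j}$ with $|h(y_j)|\le\kappa r_j/4$.*

For small $r_*$, this always happens in the Navier case. Indeed, the plane $\{h=0\}$ contains a line tangent to $\Gamma$ at $0$, so $\Gamma\cap\partial B_r$ contains a point where $|h|\lesssim r^2$.

The balls $B_{\kappa r_j/4}(y_j)$ are disjoint and lie in $B_R\cap\{|h|<\kappa|x|\}$. By Proposition 5.2(c),
$$\sum_{j=1}^m\frac1{r_j}\int_{B_{\kappa r_j/4}(y_j)}|\omega|\le2K .$$
So one term is at most $c_\eta$. For this $j$, Lemma 6.2 gives $\int_{B_{r_j}}|\omega|\le\eta r_j$. Apply (4.5) with a cutoff supported in $B_{r_j}$ and equal to $1$ on $B_{r_j/2}$. With Proposition 5.2(b), we get
$$\frac1s\int_{B_s}|b|\lesssim\eta+r_j^a\lesssim\eta\qquad\text{for all }s\le r_j/2 .$$

*Case 2: for some $j$, $|h|>\kappa r_j/4$ on $\overline\Omega\cap\partial B_{r_j}$.*

This set is connected, so $h$ has one sign on it. We are not in the Navier case, so we may replace $h$ by $-h$ and assume the sign is negative. For $s<\kappa r_j/4$, the function $\psi=\Theta(h/s)1_{B_{r_j}}$ vanishes near $\overline\Omega\cap\partial B_{r_j}$. It is therefore admissible in (4.4), which gives
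$$\frac1s\int_{B_s}|b|\lesssim\int_{B_{r_j}}G\lesssim\eta .$$

In both cases, (4.1) yields $s^{-1}\int_{B_s}|\omega|\lesssim\eta+s$ for all $s<\kappa2^{-m}r_*/4$. The implied constant is independent of $\eta$ and $t$. This proves (7.1).

**Step 2: conclusion.** Suppose $0\in S$. Choose $t_i\uparrow0$ with $\rho_{t_i}(0)\to0$, and apply Lemma 6.1 with the scales $r_i=\rho_{t_i}(0)^{1/2}$. Then $\rho_i(0)\to0$, so $0\in\Sigma$.

By (7.1), $\operatorname{curl}v=0$ in $H$. Both boundary conditions include $u\cdot n=0$, so for almost every time,
$$\int_Hv\cdot\nabla\psi=0\qquad\text{for all }\psi\in C_c^\infty(\mathbb R^3).$$
Thus $v$ is the gradient of a harmonic function, with zero Neumann data if $H$ is a half-space. After reflection, $v$ is harmonic in $\mathbb R^3$. The bound on $Y$ gives $\int_{B_r}|v|^2\lesssim r$ for large $r$, so $v=0$ by the mean value property.

Lemma 6.1 now says that $\Sigma$ is empty, a contradiction. Hence $0\notin S$, and the point is regular. ∎

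## 8. Proofs of the corollaries

**Proof of Corollary 3.** A strong solution is smooth on $\overline\Omega\times(0,T)$, and the energy bound gives $u\cdot\nabla u\in L^{5/3}_tL^{15/14}_x$. Apply (S2) after cutting off in time. For $t>T/2$ this gives $\nabla p\in L^{5/3}_t(L^{15/14}_x+L^2_x)$. After normalization, $p\in L^{5/3}_t(L^{5/3}_x+L^6_x)$. So $(u,p)$ is a local solution at every point $(x_0,T)$.

By hypothesis, there is $\delta>0$ such that $|\cos\angle(\omega(x,t),\omega(y,t))|\ge\delta$ whenever $|x-y|\le\delta$ and both vorticities exceed $M$ in size. At each time, let $e(t)$ be the direction of $\omega$ at any point of $B_{\delta/2}(x_0)$ where $|\omega|>M$. If there is no such point, choose $e(t)$ arbitrarily. Theorem 1 shows that $(x_0,T)$ is regular.

If $\Omega$ is unbounded, the quantity $J$ in (2.4) at a fixed radius tends to zero as $|x|\to\infty$, uniformly for $t$ near $T$. Lemma 2.2 then bounds $u$ outside a compact set. By compactness, $u$ is bounded in $\Omega$ near time $T$, and the standard continuation criterion applies. ∎

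**Proof of Corollary 4.** Suppose the conclusion fails for some $\delta,M,r$. We may assume $\delta\le1\le M$. Fix $t\in(T-r^2,T)$. Consider chains from $x_0$ to $x\in\mathbb R^3$ made of finitely many straight jumps and forward vortex arcs, with the arcs lying in $\mathcal U=\Omega\cap B_r(x_0)\cap\{|\omega|>M\}$. Define
$$g(x)=\sup_{\text{chains}}\big(\delta\cdot\text{total arc length}-\text{total jump length}\big).$$
Closing a chain by a jump back to $x_0$ shows that $g(x)\le|x-x_0|$. Appending a jump shows that $g$ is $1$-Lipschitz. Appending an arc shows that $\omega\cdot\nabla g\ge\delta|\omega|$ almost everywhere in $\mathcal U$.

Let $h_t(x)=\int g(x+\epsilon y)\phi(y)\,dy$, where $\phi$ is a smooth, compactly supported probability density. If $x_0\in\Gamma$, take $\phi$ supported near the inner normal at $x_0$, so that the average uses only points of $\Omega$. Since $\omega(\cdot,t)$ is continuous up to the wall, for small $\epsilon=\epsilon(t)$ we have
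$$\omega\cdot\nabla h_t\ge\tfrac\delta2|\omega|\qquad\text{on }B_{r/2}(x_0)\cap\{|\omega|>2M\}.$$
Also $|\nabla h_t|\le1$. By Theorem 2, $(x_0,T)$ is regular, a contradiction. ∎
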